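\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor={blue},citecolor={blue}]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\ov}{\overline}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\title[Ground states in generic families]
{Ground states in generic one-parameter families are periodic or Sturmian}
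\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for the map $x\mapsto dx \bmod 1$ the maximizing measures of a generic one-parameter family of $C^1$ functions form finitely many Sturmian devil's staircases and jumps between periodic orbits, and that this picture is structurally stable.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\ge2$ and let $T(x)=dx$ on the circle $\T=\R/\Z$. For a continuous function $f:\T\to\R$ put
$$
\beta(f):=\max\Big\{\int f\,d\mu\;\Big|\;\mu\text{ is a $T$-invariant probability}\Big\}.
$$
A measure attaining the maximum is a \emph{maximizing measure}, or \emph{ground state}, of $f$. An invariant probability is \emph{periodic} if it is carried by one periodic orbit.

A single typical function has a periodic ground state. This is due to Contreras \cite{Con} for Lipschitz functions, to Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} for $C^1$ functions, and to Gao, Shen and Zhang \cite{GSZ} for $C^r$ and analytic functions on the circle. Hao, Koval and Li \cite{HKL} prove prevalence for Lipschitz functions on subshifts of finite type. These theorems discard a set of exceptional functions. A one-parameter family cannot in general avoid that set, and it is there that its ground state changes.

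One family is completely understood. For $\alpha\in[0,1]$ the \emph{Sturmian measure} $\nu_\alpha$ on $\{0,1\}^\N$ is the distribution of the sequence
$$
\ell_k=\lfloor (k+1)\alpha+\rho\rfloor-\lfloor k\alpha+\rho\rfloor,\qquad k\ge 0,
$$
where $\rho$ is uniform in $[0,1)$.

\begin{Theorem}[Bousch \cite{Bou}]
Let $d=2$. For every $t$ the function $\cos 2\pi(x-t)$ has a unique maximizing measure, and under it the binary digits of $x$ are distributed according to some $\nu_\alpha$. Every $\alpha$ occurs, and $\alpha$ is rational for Lebesgue almost every $t$.
\end{Theorem}

The resulting devil's staircase, with its plateaus ordered by the Farey tree, had been seen numerically by Hunt and Ott \cite{HO}. They conjectured that in a typical family the measure of the set of parameters with optimal period at least $p$ is exponentially small in $p$. Bousch's theorem also describes the boundary of the \emph{rotation set}
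$$
R(F):=\Big\{\int F\,d\mu\;\Big|\;\mu\text{ is a $T$-invariant probability}\Big\}
$$
of $F(x)=(\cos2\pi x,\sin 2\pi x)$, known as the \emph{fish}. The curvature of this boundary is concentrated on a dense set of corners. The union of the supports of all the extremal measures has zero entropy, and in fact cubic complexity. Bochi \cite[\S2]{Boc} suggests that the first property is typical for regular functions, and asks whether the second one is.

So the problem is whether the fish is representative. Sturmian ground states have been found in other explicit families, see \cite{BM,FSS,Gao} and the survey \cite{Jen}. Much less is known about \emph{all} the members of a general family. Gao and Shen \cite{GS} prove that the maximizing measures of an analytic function which is not cohomologous to a constant have zero entropy. The Sturmian-like sets of \cite{GSZ} have linear complexity by Brown \cite{Bro}, but they are obtained only outside an exceptional set of functions, and they need not be Sturmian.

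To state our result we allow the letters $0$ and $1$ to stand for pieces of orbit. A \emph{horseshoe} $H$ is a closed interval $J\subset \T$ with two inverse branches $\tau_0,\tau_1:J\to J$ of iterates $T^{n_0}$, $T^{n_1}$, such that $\tau_0(J)$ lies strictly to the left of $\tau_1(J)$. A sequence $\ell\in\{0,1\}^\N$ codes the point $\pi(\ell)\in\bigcap_k\tau_{\ell_0}\cdots\tau_{\ell_k}(J)$. A shift invariant probability $\nu$ determines the $T$-invariant probability $\mu_\nu$ proportional to
$$
\int\sum_{0\le i<n_{\ell_0}}\delta_{T^i\pi(\ell)}\;d\nu(\ell).
$$
The measures $\mu_\alpha:=\mu_{\nu_\alpha}$ are the \emph{Sturmian measures of $H$}. They are periodic for rational $\alpha$ and non-atomic otherwise.

Let $I$ be a compact interval and let $\cF:=C^1\big(I,C^1(\T)\big)$ be the space of families $f=(f_t)_{t\in I}$. Its norm is $\max_t\big(\|f_t\|_1+\|\partial_tf_t\|_1\big)$, where $\|\cdot\|_1$ is the $C^1$ norm. Let $\cA\subset\cF$ be the subspace of the families which are affine in $t$. On a subinterval of $I$ we say that $f$ is:
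\begin{itemize}
\item \emph{Locked}, if one periodic measure is the unique maximizing measure of every $f_t$.
\item A \emph{jump}, if there are an interior point $t_*$ and two periodic measures, such that the first is the unique maximizing measure for $t<t_*$, the second is the unique one for $t>t_*$, and they are the only ergodic ones for $t=t_*$.
\item A \emph{staircase}, if there are a horseshoe and a continuous monotone function $\alpha(t)\in[0,1]$, rational at the endpoints, such that:
\begin{enumerate}
\item[(a)] $\mu_{\alpha(t)}$ is the unique maximizing measure of $f_t$.
\item[(b)] Each rational value of $\alpha$ is taken on an interval of positive length.
\item[(c)] There is $C>0$ such that, for every $n$, the set of $t$ where $\alpha(t)$ is not a fraction with denominator at most $n$ is covered by $n^2$ intervals of length $Cn^2d^{-n}$.
\end{enumerate}
\end{itemize}
By (c), each irrational value is taken only once. The \emph{data} of the subinterval are its periodic measures in the first two cases. In the third case they are the horseshoe and the values of $\alpha$ at the endpoints.

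Our main result is

\begin{MainThm}\label{ThmA}
There is an open and dense set $\cO\subset\cF$ such that for every $f\in\cO$:
\begin{enumerate}
\item The interval $I$ is divided into finitely many subintervals, on each of which $f$ is locked, a jump or a staircase.
\item The same division, with the same data, is valid for every family $g$ near $f$. In particular there is an increasing homeomorphism $h$ of $I$ such that $g_{h(t)}$ and $f_t$ have the same maximizing measures for all $t$.
\end{enumerate}
Moreover $\cO\cap\cA$ is dense in $\cA$, and every $C^\infty$ family is a limit of $C^\infty$ families of $\cO$ in the topology of $C^1\big(I,C^r(\T)\big)$, for all $1\le r<2$.
\end{MainThm}

\begin{MainCor}\label{CorB}
Let $f\in\cO$.
\begin{enumerate}
\item For every $t$, each ergodic maximizing measure of $f_t$ is periodic or is a Sturmian measure of one of finitely many horseshoes. It is unique except for finitely many $t$.
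\item The set of $t$ with no maximizing orbit of period at most $p$ has measure $O(\theta^p)$ for some $\theta<1$. The set of $t$ with no periodic maximizing measure has Hausdorff dimension zero.
\item The union over all $t$ of the supports of the maximizing measures is covered by $O(n^3)$ intervals of length $d^{-n}$.
\end{enumerate}
\end{MainCor}

The next corollary answers both of Bochi's questions for planar rotation sets of $C^1$ functions over $T$, including the cubic bound.

\begin{MainCor}\label{CorC}
For an open and dense set of $F\in C^1(\T,\R^2)$, the boundary of $R(F)$ is a finite union of segments and of arcs $\alpha\mapsto\int F\,d\mu_\alpha$, each arc given by a horseshoe. Corners are dense in these arcs, and almost every direction supports $R(F)$ at a corner. The set of invariant probabilities with $\int F\,d\mu\in\partial R(F)$ does not change when $F$ is perturbed. The union of their supports is covered by $O(n^3)$ intervals of length $d^{-n}$.
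\end{MainCor}

Staircases occur for a non-empty open set of families, see Remark~\ref{example}. The proof approximates a family by functions which are affine on the pieces of a Cantor set, and it uses that $T$ is affine too. It does not give density in $C^r$ for $r\ge2$, and it does not cover nonlinear expanding maps.

Several of our tools come from earlier work. We use sub-actions in the form given in \cite{Con}. The comparison of a maximizing set with short and almost optimal periodic orbits goes back to Yuan and Hunt \cite{YH} and Bressaud and Quas \cite{BQ}. Exchanging the futures of two optimal orbits is the usual way to obtain order properties, as in Bousch and Mairesse \cite{BM} and Bochi and Rams \cite{BR}. The momentum and the twist condition below are versions of those of ergodic transport \cite{LOT}.

The new step is Proposition~\ref{graphs}. It describes the optimal orbits by graphs built on their momenta, in a way similar to Rauzy graphs, and shows that no new cycle appears when the scale is refined. The cycles which survive at all scales have equal averages, and each equality uses up one parameter. With one parameter there are at most two independent cycles, and this leads to a horseshoe or to a jump.

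In section~\ref{S2} we reduce the problem to piecewise affine functions and study their horseshoes. Theorem~\ref{ThmA} and its corollaries are proved in section~\ref{S3}. Appendix~\ref{App} adapts the classical argument for Sturmian staircases to the uniform version that we need.

\section{Preliminaries}\label{S2}

Let $S$ be an expanding map of a compact metric space, whose inverse branches contract by $\lambda<1$, and let $g$ be Lipschitz. There is a function $u$, called a \emph{sub-action}, such that
$$
\ov g:=g-\beta(g)+u-u\circ S\le0,\qquad \Lip(u)\le\tfrac{\lambda}{1-\lambda}\Lip(g),
$$
see \cite{CLT} and \cite[\S 2]{Con}. The maximizing measures are the invariant probabilities supported on $\{\ov g=0\}$. We apply this to $T$ and to the return map of a horseshoe. In both cases $\Lip(u)\le\Lip(g)$.

Let $(x_{-k})_{k\ge0}$ and $(y_{-k})_{k\ge0}$ be pre-orbits which approach each other exponentially fast, and suppose that $\ov g(x_{-k})=0$ for $k\ge1$. Summing $\ov g(y_{-k})\le\ov g(x_{-k})$ over $k\ge1$ gives
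\begin{equation}\label{exch}
u(y_0)-u(x_0)\ge\sum_{k\ge1}\big[g(y_{-k})-g(x_{-k})\big].
\end{equation}

\subsection*{Piecewise affine functions}
The $C^\infty$ families are dense in $\cF$, and the affine ones among them are dense in $\cA$. Fix a $C^\infty$ family $f$. The differences between the averages of $f_t$ on three fixed periodic orbits trace a $C^1$ curve in the plane. After adding a small smooth function, independent of $t$, we may assume that this curve misses the origin. Then for no $t$ are all invariant measures maximizing.

Put $M:=1+\max_t\Lip(f_t)$. From now on the sub-actions for $T$ are required to satisfy $\Lip(u)\le M$. By the Arzel\`a--Ascoli theorem we have the following compactness. If $\Lip(g_j)\le M$ and $g_j\to g$ uniformly, then any sub-actions of the $g_j$ have a subsequence converging, up to constants, to a sub-action of $g$.

Let $\Lambda$ be the set of points $x$ such that, for some $t$ and some sub-action of $f_t$, the function $\ov{f_t}$ vanishes on the forward orbit of $x$. It is closed, $T(\Lambda)\subset\Lambda$, and it contains no dense orbit. Hence there is a periodic orbit $Q$ disjoint from $\Lambda$. The finite sets $Q_L:=T^{-L}(Q)$ increase with $L$ and are disjoint from $\Lambda$.

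Let $D$ be the union of the closures of the components of $\T\setminus Q_{L_0}$ which meet $\Lambda$. We take $L_0\ge1$ so large that $D\cap Q=\emptyset$, and put
$$
X:=\{x\in\T\;|\;T^kx\in D\ \text{ for all }k\ge0\}.
$$
The set $D$ is a neighborhood of $\Lambda$. By the compactness above there is $\varepsilon_0>0$ with the following property. Call $g$ \emph{admissible} if $\Lip(g)\le M$ and $\sup|g-f_t|<\varepsilon_0$ for some $t$. Then all maximizing measures of admissible functions are supported on $X$.

For $L\ge L_0$ define a finite directed graph $G$. Its vertices are the components of $\T\setminus Q_L$ which meet $X$. Its set $E$ of edges consists of the components of $\T\setminus Q_{L+1}$ which meet $X$. An edge $e$ goes from the vertex $e^-$ containing it to the vertex $e^+=T(e)$. Since $T$ is injective on each vertex, at most one edge goes from one given vertex to another, or to itself.

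We have $T(X\cap e)=X\cap e^+$. Let $J_v$ and $J_e$ be the convex hulls of $X\cap v$ and $X\cap e$. Then $J_e\subset J_{e^-}$, the map $T:J_e\to J_{e^+}$ is an affine bijection, and the points of $X$ correspond bijectively to the infinite paths of $G$. We identify each vertex with an interval of $\R$, so that $Tx=dx-c_e$ on $e$ for a constant $c_e$. A $C^1$ function $g$ is \emph{piecewise affine} if
$$
g(x)=a_e+b_e\,x\quad\text{near }J_e,\qquad\text{for all } e\in E.
$$

\begin{Lemma}\label{approx}
As $L\to\infty$, the family $f$ is approximated in $C^1(I,C^r(\T))$, for all $1\le r<2$, by $C^\infty$ families of piecewise affine functions. These belong to $\cA$ if $f$ does.
\end{Lemma}

\begin{proof}
Since $\dist(X,Q)>0$, we have $\dist(X,Q_{L+1})\ge c\,d^{-L}$ with $c>0$ independent of $L$. So there are smooth functions $\chi_e$, supported in $e$ and equal to $1$ near $J_e$, whose $k$-th derivatives are $O(d^{kL})$ for $k\le2$. Let $f_{e,t}$ be the first order Taylor polynomial of $f_t$ at a chosen point of $J_e$. Add to $f_t$ the function $\sum_e\chi_e\,(f_{e,t}-f_t)$. This function is $O(d^{-2L})$, its first derivative is $O(d^{-L})$ and its second derivative is bounded. Hence it tends to zero in $C^r$ for $r<2$. It depends linearly on $f_t$, so the same holds for its derivative in $t$.
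\end{proof}

We fix a large $L$, and with it the graph $G$. Let $\sigma$ be the shift on the bi-infinite paths $z=(z_j)_{j\in\Z}$ of $G$, and let $x(z)$ be the point with itinerary $z_0z_1\cdots$. For a piecewise affine $g$ define the \emph{momentum}
$$
p(z):=\sum_{k\ge1}d^{-k}\,b_{z_{-k}}.
$$
If $z_0=e$, then $p(\sigma z)=A_e(p(z))$, where $A_e(p):=(p+b_e)/d$. Multiplying this by $x(\sigma z)=d\,x(z)-c_e$ we get
\begin{equation}\label{dual}
g(x(z))=a_e+c_e\,p(\sigma z)+p(\sigma z)\,x(\sigma z)-p(z)\,x(z).
\end{equation}
We say that a sub-action $u$ \emph{calibrates} $z$ if $\ov g(x(\sigma^jz))=0$ for all $j\in\Z$.

\begin{Lemma}\label{mono}
Let $g$ be piecewise affine with sub-action $u$, and put
$$
\psi_v(p):=\min_{y\in J_v}\big(u(y)-py\big).
$$
Let $z$, $z'$ be calibrated by $u$, with $z_0=e$.
\begin{enumerate}
\item If $z_0$ and $z'_0$ leave the same vertex, then $\big(p(z)-p(z')\big)\big(x(z)-x(z')\big)\ge0$.
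\item $a_e+c_e\,p(\sigma z)-\beta(g)=\psi_{e^+}(p(\sigma z))-\psi_{e^-}(p(z))$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $y\in J_{e^-}$, the pre-orbit of $y$ along the past of $z$ stays in the intervals $J_{z_{-k}}$. So \eqref{exch} reads
$$
u(y)-u(x(z))\ge p(z)\,\big(y-x(z)\big).
$$
Taking $y=x(z')$ and adding the symmetric inequality gives (1). The inequality also says that $\psi_{e^-}(p(z))=u(x(z))-p(z)x(z)$. Now (2) follows from \eqref{dual} and $\ov g(x(z))=0$.
\end{proof}

\subsection*{Twisted horseshoes}
Let $H$ be a horseshoe. A point $x\in J$ and a left-infinite binary word $\omega$ determine the pre-orbit $(x_{-k})$ of $x$ under $T$ which passes through $\tau_{\omega_{-1}}x$, $\tau_{\omega_{-2}}\tau_{\omega_{-1}}x$, and so on. For $g\in C^1(\T)$ put
$$
P_g(\omega,x):=\sum_{k\ge1}d^{-k}g'(x_{-k}),\qquad B(g,\alpha):=\int g\,d\mu_\alpha .
$$
We say that $g$ is \emph{twisted} on $H$ if $P_g(\omega0,x)>P_g(\omega'1,x)$ for all $\omega$, $\omega'$ and $x\in J$. By compactness this is an open condition in $C^1(\T)$. The following proposition is proved in appendix~\ref{App}.

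\begin{Proposition}\label{stair}
Let $H$ be a horseshoe.
\begin{enumerate}
\item There is $C>0$ such that $|B(g,\alpha)-B(g,\alpha')|\le C\,\|g\|_1\,|\alpha-\alpha'|$ for all $g$, $\alpha$, $\alpha'$.
\item If $g$ is twisted, then $\nu\mapsto\int g\,d\mu_\nu$ has a unique maximum point, which is a Sturmian measure $\nu_{\alpha(g)}$. The number $\alpha(g)$ is continuous in $g$.
\item Let $(g_t)$ be a $C^1$ family of twisted functions on a compact interval. Suppose that for some $c>0$ and all $t$,
\begin{equation}\label{transv}
B(\partial_tg_t,\alpha')-B(\partial_tg_t,\alpha)\ge c\,(\alpha'-\alpha)\qquad\text{whenever }\alpha<\alpha'.
\end{equation}
Then $\alpha(g_t)$ is non-decreasing and satisfies {\rm(c)}. It takes each rational value in the interior of its range on an interval of positive length. If it is constant near an interior parameter $t$, then $\alpha$ is constant on a $C^1$ neighborhood of $g_t$.
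\end{enumerate}
\end{Proposition}

For a closed path $W$ of $G$, let $|W|$ be its length and let $\av g_W$ be the average of $g$ on its periodic orbit. The \emph{count vector} $N(W)\in\Z^E$ records how many times $W$ uses each edge. Closed paths are \emph{independent} if their count vectors are linearly independent.

A \emph{pair} $(U,V)$ consists of two independent closed paths starting at the same vertex $v$, such that the first edge of $U$ lies to the left of the first edge of $V$. It defines a horseshoe with $J=J_v$, where $\tau_0$ and $\tau_1$ are the inverse branches along $U$ and $V$. For a piecewise affine $g$, let $p_U$ and $p_V$ be the momenta after the pasts $\cdots UUU$ and $\cdots VVV$. Put
$$
m(g):=\av g_V-\av g_U,\qquad \kappa(g):=p_U-p_V,\qquad
\gamma(\alpha):=\frac{\alpha|V|}{(1-\alpha)|U|+\alpha|V|}.
$$

\begin{Lemma}\label{pair}
Let $(U,V)$ be a pair.
\begin{enumerate}
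\item $\kappa$ is a non-zero linear function of the slopes $(b_e)$.
\item Let $p$ and $p'$ be the momenta after two infinite concatenations of $U$ and $V$, ending in $U$ and in $V$ respectively. If $\kappa\ne0$, then $p-p'$ has the sign of $\kappa$. In particular $g$ is twisted when $\kappa(g)>0$.
\item There is a function $\mathcal E$, independent of the piecewise affine function $g$, such that
\begin{equation}\label{formula}
B(g,\alpha)=\av g_U+m(g)\,\gamma(\alpha)+\kappa(g)\,\mathcal E(\alpha).
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
(1). The words $U$ and $V$ begin differently, so they are not powers of a common word, and the pasts $\cdots UU$ and $\cdots VV$ are different. Removing their common final segment multiplies $\kappa$ by a power of $d$. It leaves two pasts $\omega$, $\omega'$ whose last edges $e\neq e'$ end at the same vertex. The coefficient of $b_e$ in the difference of their momenta is at least
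$$
d^{-1}-\sum\{d^{-k}\;|\;k\ge2,\ \omega'_{-k}=e\}.
$$
This is positive unless $\omega'_{-k}=e$ for all $k\ge2$. In that case $e$ and $e'$ would be two edges from one vertex to itself, which is impossible.

(2). Put $\rho_0=d^{-|U|}$ and $\rho_1=d^{-|V|}$. The paths $U$ and $V$ do not both have length one, so $\rho_0+\rho_1<1$. Following $U$ contracts the momentum towards $p_U$ by the factor $\rho_0$, and following $V$ contracts it towards $p_V$ by $\rho_1$. So the momentum after the concatenation with binary code $\omega$ is $p_V+\kappa\,\vartheta(\omega)$, where $\vartheta\in[0,1]$ is determined by
$$
\vartheta(\omega0)=1-\rho_0\big(1-\vartheta(\omega)\big),\qquad \vartheta(\omega1)=\rho_1\vartheta(\omega).
$$
Hence $\vartheta(\omega0)\ge1-\rho_0>\rho_1\ge\vartheta(\omega'1)$. Finally, $P_g(\omega,x)$ is equal to this momentum for all $x\in J_v$.

(3). Suppose that a loop $W\in\{U,V\}$ is entered with momentum $p$. After $i$ edges the momentum differs from the one on the periodic path of $W$ by $d^{-i}(p-p_W)$. Also $p-p_W$ is $\kappa$ times a bounded number which depends only on the binary code. So the sum of $a_e+c_e\,p(\sigma z)$ along the loop is $|W|\av g_W$ plus $\kappa$ times another such number. Now integrate \eqref{dual} with respect to the two-sided extension of $\mu_\alpha$. Its last two terms cancel.
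\end{proof}

By \eqref{formula} and Proposition~\ref{stair}(2), if $\kappa(g)>0$ then
$$
\alpha(g)=\Phi\big(m(g)/\kappa(g)\big),
$$
where $\Phi(\lambda)$ is the maximum point of $\lambda\gamma+\mathcal E$. The function $\Phi$ depends only on the pair. Let $\cK(U,V)$ be the set of $\lambda\in\R$ at which $\Phi$ is not locally constant.

\begin{Lemma}\label{null}
The set $\cK(U,V)$ has Lebesgue measure zero. If $\kappa(g)>0$ and $m(g)/\kappa(g)\notin\cK(U,V)$, then $\alpha$ is a rational constant on a $C^1$ neighborhood of $g$.
\end{Lemma}

\begin{proof}
Take $g$ with $\kappa(g)>0$ and scale it so that $\kappa(g)=1$. Since $U$ and $V$ are independent, some linear combination $\varphi$ of the $\chi_e$ has $m(\varphi)=1$, and $\kappa(\varphi)=0$. The functions $g_\lambda=g+(\lambda-m(g))\varphi$ are twisted and $\alpha(g_\lambda)=\Phi(\lambda)$. They satisfy \eqref{transv} because $\min\gamma'>0$. By (c), the function $\Phi$ is rational almost everywhere, and its rational level sets have countably many endpoints. This proves the first claim. The second one follows from the last assertion of Proposition~\ref{stair}(3).
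\end{proof}

\section{Proof of Theorem~\ref{ThmA}}\label{S3}

Let $K$ be a non-empty compact shift invariant set of bi-infinite paths of $G$. We call $K$ \emph{recurrent} if, for every $k$, each word of $K$ occurs in a periodic path all of whose words of length $k$ occur in $K$. The support of an invariant measure is recurrent by Poincar\'e's theorem. Hausdorff limits and closures of unions of recurrent sets are recurrent.

A \emph{circulation} on a directed graph is a real function on its arrows whose incoming and outgoing sums agree at every vertex. The proof rests on the following proposition, which we prove at the end of the section.

\begin{Proposition}\label{graphs}
Let $g$ be piecewise affine with $\Lip(g)\le M$, and let $K$ be a recurrent set calibrated by a sub-action of $g$. There are directed graphs $\Gamma_n$, $n\ge1$, with arrows labelled by $E$, which have the properties below. The constant $C$ depends only on $G$ and $M$.
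\begin{enumerate}
\item $\Gamma_n$ has at most $Cn$ vertices and is a disjoint union of strongly connected graphs. The labels along a path form a path of $G$, and arrows leaving the same vertex have different labels.
\item For some $k=k(n)$, every bi-infinite path of $G$ whose words of length $k$ occur in $K$ lifts to $\Gamma_n$, by a sliding block code. Every arrow is used by the lift of some $z\in K$.
\item If $W$ is the label of a closed path of $\Gamma_n$, then $|\av g_W-\beta(g)|\le Cn^2d^{-n}$.
\item A circulation on $\Gamma_n$ is determined by its sums over the arrows with each label. The dimension $r_n$ of the space of circulations is non-increasing in $n$.
\end{enumerate}
\end{Proposition}

Let $g$ be admissible and piecewise affine. Let $K(g)$ be the closure of the union of all the recurrent sets which are calibrated by some sub-action of $g$. It is recurrent, and it contains the two-sided supports of the maximizing measures.

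\begin{Lemma}\label{usc}
Every sub-action of $g$ calibrates $K(g)$. For every $k$ there is a neighborhood of $g$ in $C^0(\T)$ such that, if $\tilde g$ is admissible and belongs to it, all words of length $k$ in the supports of the maximizing measures of $\tilde g$ occur in $K(g)$.
\end{Lemma}

\begin{proof}
Let $K$ be recurrent and calibrated by some sub-action, and let $z\in K$. Lift $z_0\cdots z_{j-1}$ to $\Gamma_n$ and close it with at most $Cn$ further arrows. By (3), the sum of $g-\beta(g)$ on the resulting periodic orbit tends to zero as $n\to\infty$, with $j$ fixed. For any sub-action this is also the sum of $\ov g\le0$, so each term of the latter sum tends to zero. The orbit passes within $d^{-j}$ of $x(z)$. Letting $j\to\infty$ gives $\ov g(x(z))=0$, which proves the first claim.

Let admissible functions $g_j$ converge uniformly to $g$. Any Hausdorff limit of two-sided supports of maximizing measures of the $g_j$ is recurrent, and it is calibrated by a limit of sub-actions. So it is contained in $K(g)$. This proves the second claim.
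\end{proof}

Thus Proposition~\ref{graphs} applies to $K(g)$, and we define
$$
r(g):=\lim_n r_n\ge1 .
$$

From now on $f$ denotes an approximating family given by Lemma~\ref{approx}. We perturb it to
\begin{equation}\label{pert}
f_t+\sum_{e\in E}\big(\xi_e+t\,\xi'_e+\eta_e\,x\big)\chi_e ,
\end{equation}
with $(\xi,\xi',\eta)$ in a small cube around the origin. All these functions are piecewise affine and admissible, and so are admissible all functions $C^1$-close to them. The family \eqref{pert} is in $\cA$ if $f$ is. We denote it again by $f$, and write $m(t)=m(f_t)$ and $\kappa(t)=\kappa(f_t)$.

\begin{Lemma}\label{generic}
For almost every $(\xi,\xi',\eta)$ the following hold.
\begin{enumerate}
\item[(G1)] $r(f_t)\le2$ for all $t\in I$, and $r(f_t)=1$ at the endpoints of $I$.
\item[(G2)] For any independent closed paths $U$, $V$, the zeros of $t\mapsto\av{f_t}_V-\av{f_t}_U$ are simple.
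\item[(G3)] For every pair, $m(t)$ and $\kappa(t)$ have no common zero.
\item[(G4)] For every pair, if $\kappa(t)>0$ and $m(t)/\kappa(t)\in\cK(U,V)$, then $(m/\kappa)'(t)\neq0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(G1). Fix $\xi'$ and $\eta$. For a count vector $N$ write $\hat N=N/\sum_eN_e$. Let $\Theta_t(N)$ be the largest average of \eqref{pert}, taken with $\xi=0$, on a closed path with count vector $N$. It is Lipschitz in $t$, uniformly in $N$. For general $\xi$ the largest average is $\Theta_t(N)+\xi\cdot\hat N$, and it is at most $\beta(f_t)$.

Suppose that $r(f_t)\ge3$, and let $n\ge2$. The circulations on $\Gamma_n$ are spanned by its simple cycles. So Proposition~\ref{graphs} gives three independent closed paths of length at most $Cn$, whose averages are within $Cn^2d^{-n}$ of $\beta(f_t)$. Their count vectors satisfy
\begin{equation}\label{ties}
\big|\,\xi\cdot(\hat N_i-\hat N_0)+\Theta_t(N_i)-\Theta_t(N_0)\big|\le Cn^2d^{-n},\qquad i=1,2.
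\end{equation}
Fix $N_0,N_1,N_2$. If \eqref{ties} holds for some $t$, then the point $\big(\xi\cdot(\hat N_i-\hat N_0)\big)_{i=1,2}$ lies in a neighborhood of a Lipschitz curve, and this neighborhood has area $O(n^2d^{-n})$. The vectors $\hat N_1-\hat N_0$ and $\hat N_2-\hat N_0$ are linearly independent and have denominators at most $(Cn)^2$. So they have a $2\times2$ minor of absolute value at least $(Cn)^{-4}$. Hence the set of such $\xi$ in the cube has measure $O(n^6d^{-n})$.

The number of triples of count vectors is polynomial in $n$, because $E$ is fixed. Therefore the parameters for which $r(f_t)\ge3$ for some $t$ lie, for every $n$, in a closed set of measure $n^{O(1)}d^{-n}$. They form a null set. For a fixed $t$, the same argument with two paths shows that $r(f_t)=1$ almost everywhere.

For the other conditions it is enough to treat one choice of $U$ and $V$, since there are countably many. Put $\zeta=\hat N(V)-\hat N(U)\ne0$, $s=\xi\cdot\zeta$ and $s'=\xi'\cdot\zeta$. Then
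$$
\av{f_t}_V-\av{f_t}_U=m_0(t)+s+ts',
$$
where $m_0$ is smooth. Neither $m_0$ nor $\kappa$ depends on $\xi$ or $\xi'$.

(G2). At a multiple zero, $(s,s')$ lies on the curve $t\mapsto\big(tm_0'(t)-m_0(t),\,-m_0'(t)\big)$, which is a null set.

(G3). Fix $\xi'$. By Lemma~\ref{pair}(1), the parameters $(\xi,\eta)$ translate the curve $t\mapsto(m(t),\kappa(t))$ through a linear map onto $\R^2$. Almost every translate misses the origin.

(G4). If the condition fails, then $m=\lambda\kappa$ and $m'=\lambda\kappa'$ at some $t$, with $\lambda\in\cK(U,V)$. These two equations express $(s,s')$ as a smooth function of $(t,\lambda)$. The set $I\times\cK(U,V)$ is null by Lemma~\ref{null}, and so is its image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
Let $\cO$ be the set of families having a neighborhood in which all families satisfy (1), with one common division and common data. It is open. We show that it contains every family $f$ which satisfies Lemma~\ref{generic}. Together with Lemma~\ref{approx} this proves all the density statements.

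\smallskip
\emph{Step 1. The set $K(f_{t_0})$.} Fix $t_0\in I$, put $K=K(f_{t_0})$, and choose $n$ with $r_n=r(f_{t_0})$. We claim that one of the following holds.
\begin{enumerate}
\item[(i)] $K$ is one periodic orbit.
\item[(ii)] $K$ is the union of two independent periodic orbits.
\item[(iii)] There is a pair $(U,V)$ with $\kappa(t_0)>0$ such that all bi-infinite paths of $\Gamma_n$ are concatenations of two loops labelled $U$ and $V$.
\end{enumerate}

A strongly connected graph has $\#\text{arrows}-\#\text{vertices}+1$ independent circulations. So if $r_n=1$ then $\Gamma_n$ is a cycle, and (i) holds. If $r_n=2$ and $\Gamma_n$ is disconnected, it consists of two cycles, and (ii) holds by Proposition~\ref{graphs}(4).

In the remaining case $\Gamma_n$ is strongly connected. One vertex has two outgoing arrows and all the others have one. Every bi-infinite path is then a concatenation of the two first return loops at that vertex. By Proposition~\ref{graphs}(1),(4), their labels, suitably ordered, form a pair $(U,V)$. Each loop is followed by some element of $K$.

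Suppose that $\kappa(t_0)=0$. Then every $z\in K$ starts and ends each of its loops with momentum $p_U=p_V$. Summing Lemma~\ref{mono}(2) along a loop and using \eqref{dual}, we get $\av{f_{t_0}}_U=\beta(f_{t_0})=\av{f_{t_0}}_V$. This contradicts (G3).

Suppose that $\kappa(t_0)<0$ and that some $z\in K$ uses both loops. By recurrence there are periodic paths which use both loops and whose words, up to any prescribed length, occur in $K$. A periodic path using both loops contains both transitions $UV$ and $VU$. Since the lift is a sliding block code, both transitions occur in $K$. At the transition $UV$ the momentum is smaller than at $VU$, by Lemma~\ref{pair}(2), while the position is larger. This contradicts Lemma~\ref{mono}(1). So if $\kappa(t_0)<0$, then $K$ consists of the periodic orbits of $U$ and $V$, which is (ii). The claim follows.

\smallskip
\emph{Step 2. The local picture.} Call a parameter $t$ \emph{stable} if all functions $C^1$-close to $f_t$ have the same unique maximizing measure, and this measure is periodic. Below, $g$ is any family close enough to $f$, and $t$ varies in a small closed neighborhood $I_0$ of $t_0$ in $I$, which does not depend on $g$.

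In case (i), Lemma~\ref{usc} shows that $t_0$ is stable. By (G1) this applies to the endpoints of $I$. Whenever $t_0$ is stable, $g$ is locked on $I_0$.

In case (ii), Lemma~\ref{usc} shows that the maximizing measures of $g_t$ are carried by the two periodic orbits. Both are maximizing for $f_{t_0}$. By (G2), the difference of the averages of $g_t$ on them is strictly monotone on $I_0$. All $t\ne t_0$ in $I_0$ are stable.

In case (iii), Lemma~\ref{usc} and Proposition~\ref{graphs}(2) show that each maximizing measure of a function close to $f_{t_0}$ lifts to $\Gamma_n$. So it has the form $\mu_\nu$ for the horseshoe of $(U,V)$. Such a function is also twisted, by Lemma~\ref{pair}(2). By Proposition~\ref{stair}(2), the unique maximizing measure of $g_t$ is $\mu_{\alpha(g_t)}$.

Put $\lambda(t)=m(t)/\kappa(t)$. If $\lambda(t_0)\notin\cK(U,V)$, then $t_0$ is stable by Lemma~\ref{null}. Otherwise $\lambda'(t_0)\ne0$ by (G4). Reversing the parameter if necessary, assume that $\lambda'>0$ on $I_0$. By \eqref{formula},
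$$
B\big(\partial_t(f_t/\kappa(t)),\alpha'\big)-B\big(\partial_t(f_t/\kappa(t)),\alpha\big)
=\lambda'(t)\,\big(\gamma(\alpha')-\gamma(\alpha)\big).
$$
So the family $f_t/\kappa(t)$ satisfies \eqref{transv} on $I_0$. By Proposition~\ref{stair}(1) so does $g_t/\kappa(t)$, with a smaller constant. Dividing by $\kappa(t)>0$ does not change the maximizing measures. Hence the conclusions of Proposition~\ref{stair}(3) hold for $\alpha(g_t)$. In particular almost every $t\in I_0$ is stable.

\smallskip
\emph{Step 3. The division.} The stable parameters are dense and include the endpoints of $I$. By compactness we can divide $I$, at finitely many stable parameters, into subintervals each of which lies in some $I_0$. For $g$ close to $f$ and $t$ close to a division point, $g_t$ has the same periodic maximizing measure as $f$ has at that point.

If $I_0$ comes from a stable parameter, then $g$ is locked on the subinterval. If $I_0$ comes from case (ii), then $g$ is locked or a jump, according to the measures at the two endpoints. In the remaining case, the uniqueness in Proposition~\ref{stair}(2) shows that $\alpha(g_t)$ is constant near each endpoint, with a rational value independent of $g$. Together with Proposition~\ref{stair}(3) this gives (a), (b) and (c). In all cases the data do not depend on $g$, and so $f\in\cO$.

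It remains to define $h$ on each subinterval. If it is locked, take the identity. For a jump, take a homeomorphism which matches the two points $t_*$. For a staircase, map each level set of $\alpha(f_t)$ affinely onto the level set of $\alpha(g_t)$ with the same value. By (b) and (c), these two sets are both intervals or both points. So $h$ is an increasing bijection, and hence a homeomorphism.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{CorB} and~\ref{CorC}]
Item (1) of Corollary~\ref{CorB} is immediate. If $\alpha$ has denominator at most $n$, then $\mu_\alpha$ has period at most $n\max(n_0,n_1)$. So (2) follows from (c). A point in the support of $\mu_\alpha$ has the form $T^i\pi(\ell)$, with $i<\max(n_0,n_1)$ and $\ell$ in the support of $\nu_\alpha$. It is determined up to $O(d^{-n})$ by $i$ and the first $n$ letters of $\ell$. There are $O(n^3)$ words of length $n$ in the supports of all Sturmian measures \cite{Mig}, and this gives (3).

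For $F=(F_1,F_2)$ consider the four families $\pm F_1+tF_2$ and $tF_1\pm F_2$, with $t\in[-1,1]$. Each of them defines an isomorphism from $C^1(\T,\R^2)$ onto $\cA$. So all four belong to $\cO$ for an open and dense set of $F$. Their maximizing measures are exactly the measures with $\int F\,d\mu\in\partial R(F)$. A jump gives a segment of the boundary, and a staircase gives an arc. A parameter interval on which the maximizing measure is constant gives a corner. The remaining assertions follow from (b), (c), Theorem~\ref{ThmA}(2) and Corollary~\ref{CorB}(3).
\end{proof}

We now give the postponed proof.

\begin{proof}[Proof of Proposition~\ref{graphs}]
Consider the compact subsets of $[-M,M]$
$$
P_e:=\{p(z)\;|\;z\in K,\ z_0=e\},\qquad P_v:=\bigcup_{e^-=v}P_e .
$$
By the invariance of $K$ and Lemma~\ref{mono}(1),
\begin{gather}
P_w=\bigcup_{e^+=w}A_e(P_e),\label{cover}\\
P_e\le P_{e'}\qquad\text{if $e^-=e'^-$ and $e$ lies to the left of $e'$}.\label{order}
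\end{gather}
Here \eqref{order} means that no element of $P_e$ exceeds an element of $P_{e'}$.

\smallskip
\emph{The graphs.} A \emph{gap} of a compact subset of $\R$ is a bounded component of its complement. Given $\delta>0$, cut the sets $P_v$ at all their gaps longer than $\delta$, and possibly at some gaps of length exactly $\delta$. Call the resulting pieces \emph{blocks}. They will be the vertices of a graph.

Let $Y$ be a block which meets $P_e$, with $Y\subset P_{e^-}$. By \eqref{order}, every point of $Y$ lying strictly between two points of $P_e$ belongs to $P_e$. So $Y\cap P_e$ has no gap longer than $\delta$, and $A_e(Y\cap P_e)$ has no gap longer than $\delta/d$. Hence this image lies in a single block of $P_{e^+}$. We draw an arrow labelled $e$ from $Y$ to that block.

Let $\Gamma_n$ be the graph obtained by cutting exactly the gaps longer than $\delta=d^{-n}$.

\smallskip
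\emph{Size of the blocks.} Let $v_n$ be the number of blocks of $\Gamma_n$, and let $\Delta_n$ be the sum of their diameters. By \eqref{order}, the non-empty sets $P_e$ at a given vertex are linearly ordered. Those which meet a given block are consecutive, and two consecutive ones meet at most one common block. Therefore $\Gamma_n$ has at most $v_n+\#E$ arrows.

Each arrow gives a set $A_e(Y\cap P_e)$ which lies in one block of $\Gamma_{n+1}$. By \eqref{cover} these sets cover all the blocks of $\Gamma_{n+1}$. Also $\sum_e\operatorname{diam}(Y\cap P_e)\le\operatorname{diam}Y$, by \eqref{order}. It follows that
$$
v_{n+1}\le v_n+\#E,\qquad \Delta_{n+1}\le \Delta_n/d+(v_n+\#E)\,d^{-n-1}.
$$
Hence $v_n\le Cn$ and $\Delta_n\le Cn^2d^{-n}$.

\smallskip
\emph{Items (1) and (2).} Distinct blocks of $P_v$ are more than $\delta=d^{-n}$ apart. Let $y$ be a path whose words of length $k$ occur in $K$. For each $j$ choose $z\in K$ with $z_{-k+1}\cdots z_0=y_{j-k+1}\cdots y_j$. If $k$ is large, then
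$$
|p(\sigma^jy)-p(z)|<\delta/2,\qquad |p(\sigma^{j+1}y)-p(\sigma z)|<\delta/2 .
$$
So exactly one block $Y_j$ at the vertex $y_j^-$ is within $\delta/2$ of $p(\sigma^jy)$. It is the block containing $p(z)$, and it depends only on $y_{j-k+1}\cdots y_j$. The arrow labelled $y_j$ goes from $Y_j$ to $Y_{j+1}$. This defines the lift.

By construction every arrow is used by some $z\in K$. Since $K$ is recurrent, it is also used by the lift of a periodic path. So every arrow lies on a cycle, and $\Gamma_n$ is a disjoint union of strongly connected graphs. The other assertions of (1) are clear.

\smallskip
\emph{Item (3).} Consider a closed path with vertices $Y_j$ and labels $e_j$, where $j$ is taken modulo $|W|$. Choose $p_j\in Y_j\cap P_{e_j}$ and put $q_{j+1}=A_{e_j}(p_j)\in Y_{j+1}$. Then $|p_j-q_j|\le \Delta_n$. Let $\hat p_j$ be the momenta of the periodic path $W$. They satisfy
$$
|\hat p_{j+1}-q_{j+1}|=|\hat p_j-p_j|/d\le\big(|\hat p_j-q_j|+\Delta_n\big)/d ,
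$$
so $|\hat p_j-q_j|\le \Delta_n$ for all $j$. By \eqref{dual} and Lemma~\ref{mono}(2),
\begin{align*}
|W|\,\big(\av g_W-\beta(g)\big)
&=\sum_j\big(a_{e_j}+c_{e_j}\hat p_{j+1}-\beta(g)\big)\\
&=\sum_j\big(\psi_{e_j^+}(q_{j+1})-\psi_{e_j^-}(p_j)\big)+O(|W|\Delta_n).
\end{align*}
The functions $\psi_v$ are Lipschitz, with a constant depending only on $G$. After shifting the index in its first term, the last sum is therefore $O(|W|\Delta_n)$. This proves (3).

\smallskip
\emph{Item (4).} Start with no cuts. Then each label appears on at most one arrow, so a circulation is determined by its sums over the labels. Now cut the gaps one at a time, in order of non-increasing length. The graphs $\Gamma_n$ appear along this sequence. At each step the new graph projects onto the old one, preserving labels, and circulations project to circulations. It is enough to show that this projection is injective on circulations.

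Let the gap being cut have length $\delta$, and let it divide the block $Y$ into $Y'$ and $Y''$. For every old arrow, the corresponding image set has no gap longer than $\delta/d$, so it lies in a single new block. By \eqref{order}, at most one set $P_e$ meets both $Y'$ and $Y''$. Thus every old arrow has exactly one new arrow above it, with at most one exception. Above the exceptional arrow there are two. They leave $Y'$ and $Y''$, and they end at the same block.

A circulation which projects to zero vanishes on all the other arrows, and it takes values $s$ and $-s$ on these two. At least one of $Y'$, $Y''$ is not their common endpoint. At that vertex the incoming sum is $0$ and the outgoing sum is $\pm s$. Hence $s=0$.
\end{proof}

\begin{Remark}\label{example}
Here is an open set of families with non-constant staircases. Take $d=4$, $J=[0,\frac13]$, $\tau_0(x)=x/4$ and $\tau_1(x)=(x+1)/4$. Let $Y$ be the Cantor set of this horseshoe. Let $g_t$ be a smooth family with $g_t(x)=x$ near $\tau_0J$ and $g_t(x)=t$ near $\tau_1J$. It is twisted and satisfies \eqref{transv}. On a long enough parameter interval, $\alpha(g_t)$ is not constant.

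Let $D'$ be a small neighborhood of $\tau_0J\cup\tau_1J$. For $x\in D'$ we have $\dist(x,Y)\le\frac14\dist(Tx,Y)$. So $\int\dist(x,Y)\,d\mu\le\mu(\T\setminus D')$ for every invariant $\mu$. For $\tilde g$ near $g_t$, extend a sub-action of $\tilde g|_Y$ to a Lipschitz function on $\T$. This shows that $\int\tilde g\,d\mu$ exceeds the maximum over $Y$ by at most $C\mu(\T\setminus D')$. Now take a smooth $\varphi\ge0$ which vanishes near $\tau_0J\cup\tau_1J$ and is larger than $C$ outside $D'$. Every family near $g_t-\varphi$ has all its maximizing measures on $Y$, and Proposition~\ref{stair} applies to it.
\end{Remark}

\appendix

\section{Sturmian staircases}\label{App}

Here we prove Proposition~\ref{stair}, by a version of the argument of \cite{Bou,BM}.

A set of binary words closed under taking subwords is \emph{balanced} if the numbers of ones in any two of its words of equal length differ by at most one. We use two classical facts, see \cite{MH} and \cite[Chapter 2]{Lot}. Such a set is unbalanced if and only if it contains $0w0$ and $1w1$ for some word $w$. A non-empty subshift whose set of words is balanced carries a unique invariant probability, which is one of the $\nu_\alpha$.

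Write $S_g(\ell):=\sum_{i<n_{\ell_0}}g(T^i\pi(\ell))$, so that
$$
\int g\,d\mu_\nu=\int S_g\,d\nu\Big/\int n_{\ell_0}\,d\nu .
$$

\smallskip
\emph{Item (1).} If $\ell$ and $\ell'$ have the same first $n$ letters, then $|S_g(\ell)-S_g(\ell')|\le C\|g\|_1d^{-n}$. Realize $\nu_\alpha$ and $\nu_{\alpha'}$ with the same random number $\rho$. The integers $\lfloor k\alpha+\rho\rfloor$ and $\lfloor k\alpha'+\rho\rfloor$ differ with probability at most $k|\alpha-\alpha'|$. So the first $n$ letters of the two sequences differ with probability at most $n^2|\alpha-\alpha'|$. Summing over the position of the first difference gives
$$
\Big|\int S_g\,d\nu_\alpha-\int S_g\,d\nu_{\alpha'}\Big|\le C\|g\|_1|\alpha-\alpha'| .
$$
The denominator $(1-\alpha)n_0+\alpha n_1$ is affine in $\alpha$ and at least $1$, and (1) follows.

\smallskip
\emph{Item (2).} Let $\beta_H(g)$ be the maximum of $\int g\,d\mu_\nu$. Regard $S:=S_g-\beta_H(g)\,n_{\ell_0}$ as a Lipschitz function on the Cantor set $\pi(\{0,1\}^\N)$. Its maximal integral for the return map is zero. Let $u$ be a sub-action and let $\ov S\le0$ be the corresponding function, so that $\Lip(\ov S)\le C\|g\|_1$. Let $Z$ be the set of two-sided sequences along which $\ov S$ vanishes. The maximizing $\nu$ are those carried by $Z$.

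Suppose that $0w0$ and $1w1$ both occur in $Z$. Place the origin at the last letter of each. We obtain pasts $\omega=\cdots0w$ and $\omega'=\cdots1w$, and points $x\in\tau_0J$ and $x'\in\tau_1J$, so that $x<x'$. Applying \eqref{exch} twice,
$$
\int_x^{x'}P_g(\omega,y)\,dy\;\le\;u(x')-u(x)\;\le\;\int_x^{x'}P_g(\omega',y)\,dy .
$$
The terms coming from $w$ cancel in $P_g(\omega,y)-P_g(\omega',y)$. What remains is a positive multiple of $P_g(\cdots0,y')-P_g(\cdots1,y')$ at some $y'\in J$, which is positive because $g$ is twisted. This is a contradiction. So the set of words of $Z$ is balanced, and the maximum point is a unique $\nu_{\alpha(g)}$. The continuity of $\alpha(g)$ follows from this uniqueness and the continuity of $B$.

\smallskip
\emph{Item (3).} Write $\alpha(t)=\alpha(g_t)$ and $B_t=B(g_t,\cdot)$. By \eqref{transv}, for $\alpha<\alpha'$,
\begin{equation}\label{incr}
\tfrac{d}{dt}\big(B_t(\alpha')-B_t(\alpha)\big)\ge c\,(\alpha'-\alpha).
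\end{equation}
Since $\alpha(t)$ is the unique maximum point of $B_t$, it is non-decreasing.

Consider a word of length $n$, with partial sums $s_0=0,s_1,\dots,s_n$. It has positive $\nu_\alpha$-measure if and only if $|s_k-s_j-(k-j)\alpha|<1$ for all $j<k$. These $\alpha$ form an open interval whose endpoints are fractions with denominator at most $n$.

Let $r<r'$ be consecutive fractions with denominator at most $n$, and suppose that $r<\alpha(t)<r'$. By the previous paragraph, every word of length $n$ in the support of $\nu_r$ or $\nu_{r'}$ occurs in the support of $\nu_{\alpha(t)}$, where $\ov S=0$. So $\ov S\ge-Cd^{-n}$ on both supports, and
\begin{equation}\label{farey}
0\le\beta_H(g_t)-B_t(r)\le Cd^{-n},\qquad 0\le\beta_H(g_t)-B_t(r')\le Cd^{-n}.
\end{equation}
Since $r'-r\ge n^{-2}$, inequality \eqref{incr} confines these $t$ to an interval of length $Cn^2d^{-n}$. There are at most $n^2$ choices of $(r,r')$. This proves (c).

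Suppose that a fraction $r=p/q$ in the interior of the range is taken at a single parameter $t_*$. For $n\ge q$ let $r_n^-<r<r_n^+$ be its neighbors among the fractions with denominator at most $n$. Letting $t$ tend to $t_*$ from each side in \eqref{farey}, we get
$$
\beta_H(g_{t_*})-B_{t_*}(r_n^\pm)\le Cd^{-n}.
$$
Fix one sub-action for $g_{t_*}$. The periodic sequences of slopes $r_n^\pm$ have period at most $n$, and $\ov S\le0$. So $\ov S\ge-Cnd^{-n}$ along them. The one of slope $r_n^+$ contains a word of length $q$ with at least $p+1$ ones. The one of slope $r_n^-$ contains a word of length $q$ with at most $p-1$ ones. Passing to the limit, $Z$ contains words of both kinds. This contradicts that its set of words is balanced.

Finally, suppose that $\alpha$ is equal to $r$ on $[t-s,t+s]$ for some $s>0$. By \eqref{incr} we have $B_t(\alpha')-B_t(r)\le-cs\,|\alpha'-r|$ for all $\alpha'$. By item (1), if $\tilde g$ is $C^1$-close to $g_t$, then $B(\tilde g,\alpha')<B(\tilde g,r)$ for all $\alpha'\ne r$. Such a function $\tilde g$ is twisted, and so $\alpha(\tilde g)=r$. \qed

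\end{document}
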